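\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\sa}{\mathsf a}
\newcommand{\sn}{\mathsf n}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
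\newcommand{\SO}{\operatorname{SO}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Approximation of measured laminations]{Approximation of measured laminations by generic mapping class group orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the generic Diophantine exponents for the action of the mapping class group of a surface of finite type on its space of measured laminations. For almost every orbit and almost every target, the critical exponent and the uniform critical exponent are both $1/2$, in every genus. The proof combines the Kakeya maximal inequality with a mean ergodic theorem for the Teichm\"uller horocycle flow.
\end{abstract}

\maketitle

\section{Introduction}
Let $\Sigma$ be an oriented surface of genus $g$ with $n$ punctures, where $h=6g-6+2n>0$. Let $\G$ be its mapping class group and $\ML$ its space of compactly supported measured laminations. This space is a piecewise linear cone homeomorphic to $\R^h$. The group $\G$ preserves the Thurston measure $m$ on $\ML$ and acts ergodically \cite{Mas85,LM08}, so almost every orbit is dense. We ask how fast such an orbit approaches a given target.

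Fix a finite set $\mathcal C$ of simple closed curves whose intersection numbers determine a lamination, and put
$$d(u,v)=\max_{c\in\mathcal C}|i(u,c)-i(v,c)|,\qquad \ell(u)=d(u,0),\qquad \|\g\|=\sup_{u\ne0}\frac{\ell(\g u)}{\ell(u)}.$$
Another choice of $\mathcal C$ changes these quantities by bounded factors. Write $\G_T=\{\g\in\G:\|\g\|\le T\}$ and
$$\cN(u,v;T,\delta)=\#\{\g\in\G_T: d(\g u,v)\le\delta\}.$$
For the once-punctured torus, $\G=\SL_2(\Z)$ acts linearly on $\ML=\R^2/\{\pm1\}$, and $\|\g\|$ is comparable to the matrix norm. Laurent and Nogueira \cite{LN12a} introduced two exponents in that case, and their definition makes sense for every surface.

\begin{Def}
The \emph{critical exponent} $\mu(u,v)$ is the supremum of those $\alpha$ for which $d(\g u,v)\le\|\g\|^{-\alpha}$ has infinitely many solutions $\g\in\G$. The \emph{uniform critical exponent} $\hat\mu(u,v)$ is the supremum of those $\alpha$ for which $\cN(u,v;T,T^{-\alpha})>0$ for all large $T$.
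\end{Def}

Both exponents are $\G\times\G$-invariant, hence almost everywhere constant. For $\SL_2(\Z)$, Laurent and Nogueira proved that the generic values satisfy
\begin{equation}\label{e:LN}
\tfrac13\le\hat\mu\le\mu\le\tfrac12,
\end{equation}
and asked for the exact values. For a general lattice in $\SL_2(\R)$ acting on the plane, the upper bound $1/2$ is in \cite{LN12b}, and a positive lower bound follows from work of Maucourant and Weiss \cite{MW12}. Kelmer \cite{Kel16} obtained the lower bound $(1-2\tau)/3$, where $\tau$ measures the spectral gap, and suggested that the true value may be $1/2$ whatever the gap. Ghosh, Gorodnik and Nevo \cite{GGN18} found exact exponents for many lattice actions on homogeneous spaces under a temperedness hypothesis, and listed the linear actions as an open case.

When $h>2$ the action is only piecewise linear, and there is no ambient Lie group. Orbit closures and locally finite invariant measures were classified by Lindenstrauss and Mirzakhani \cite{LM08} and by Hamenst\"adt \cite{Ham09}. There are counting theorems for the discrete orbits of multicurves \cite{Mir08,EMM22} and for orbits in Teichm\"uller space \cite{ABEM12,AH20}. We know of no earlier determination of the rate of approximation by dense orbits. We show that, on every surface, the generic rate is the best one that the number of available orbit points permits.

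\begin{thm}\label{t:main}
Let $\Sigma$ be any surface as above.
\begin{enumerate}
\item For almost every $(u,v)\in\ML\times\ML$,
$$\hat\mu(u,v)=\mu(u,v)=\frac12.$$
\item For almost every $(u,v)$ and every $0<\alpha<1/2$,
$$\cN(u,v;T,T^{-\alpha})=T^{h(1/2-\alpha)+o(1)}\qquad(T\to\infty).$$
\item For almost every $u$ and every $\alpha\ge1/2$, the set $\{v:\mu(u,v)\ge\alpha\}$ has Hausdorff dimension $(3g-3+n)/\alpha$.
\end{enumerate}
\end{thm}

\begin{rem}
For the once-punctured torus, the first part says that both exponents in \eqref{e:LN} equal $1/2$. The main point is that this value persists for $h>2$. There the Teichm\"uller flow expands different directions at different rates, so a round target is badly distorted by renormalization. Neither these rates nor the size of the spectral gap affects the answer.
\end{rem}

\begin{rem}
The lower bounds use the Kakeya maximal inequality in $\R^{h+1}$, stated as Theorem \ref{t:kakeya}. It is a consequence of the local smoothing theorem proved in the recent preprint \cite{OAI26}; see also \cite{Wan26}. We use it as a black box, and only in Proposition \ref{p:kakeya}. The upper bounds do not depend on it.
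\end{rem}

\begin{rem}
The Kakeya problem enters as follows. After renormalization we have about $N^h$ integer matrices $B$ of norm about $N$. We must show that for a typical vector $\lambda$ the points $B\lambda$ do not cluster at unit scale. For a suitable integer vector $z_0$, the points $Bz_0$ are essentially distinct lattice points. Thus the moving points $B(\lambda+sz_0)$ have separated velocities, and their trajectories form a Kakeya configuration in $\R^{h+1}$. It follows that the unit neighborhood of the orbit has density at least $N^{-\epsilon}$ in a ball of radius about $N$. An orthogonality argument then shows that a slightly larger neighborhood contains nearly all targets.
\end{rem}

\begin{rem}
Kelmer's bound $(1-2\tau)/3$ holds for every nonzero target and almost every orbit. Our argument averages over both, and it does not determine the exponents of a prescribed orbit or a prescribed target.
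\end{rem}

\section{Preliminaries and notation}
\subsection{Notation}
The symbols $\ll$, $\gg$, $\asymp$ and $O(\cdot)$ have their usual meaning. Implied constants may depend on $\Sigma$, on $\mathcal C$, and on the chart and cutoff functions fixed below. On $\R^h$ we write $|\cdot|$ for the Euclidean norm. Lebesgue measure is denoted by $\vol$.

\subsection{Coordinates}\label{s:coord}
We recall some standard facts; see \cite{FLP79,PH92,LM08,ABEM12}. We identify measured laminations with measured foliations. In train track charts $m$ is a multiple of Lebesgue measure, and both mapping classes and the functions $i(\cdot,c)$ are piecewise linear. Hence $d$ is locally bi-Lipschitz to the Euclidean metric of a chart, and each $\g\in\G$ is bi-Lipschitz for $d$. The intersection number is continuous, $\G$-invariant and homogeneous in each variable, so $i(x,y)\ll\ell(x)\ell(y)$. We call $x\ne0$ \emph{uniquely ergodic} if $i(x,z)=0$ only when $z$ is a multiple of $x$. Almost every lamination has this property \cite{Mas82,Vee82}.

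A pair $(x,y)$ \emph{fills} if $i(x,z)+i(y,z)>0$ for all $z\ne0$. The map $q\mapsto(|\mathrm{Re}\sqrt q|,|\mathrm{Im}\sqrt q|)$ identifies the space of marked nonzero integrable quadratic differentials with the open set $\cQ\subset\ML\times\ML$ of filling pairs \cite{GM91}, and $\area(x,y)=i(x,y)$. The action of $\G$ on $\cQ$ is properly discontinuous, so for compact $\cK\subset\cQ$,
\begin{equation}\label{e:proper}
\sup_{q\in\cQ}\#\{\g\in\G:\g q\in\cK\}<\infty.
\end{equation}

The open stratum of $\cQ$ has period coordinates in $\R^h\times\R^h$. They are the classes of $\mathrm{Re}\sqrt q$ and $\mathrm{Im}\sqrt q$ in the anti-invariant cohomology of the orientation double cover, written in an integral basis. In these coordinates the area is a bilinear form $\omega(x,y)$, and mapping classes act locally by
\begin{equation}\label{e:local}
(x,y)\mapsto(Bx,By),\qquad B\in\GL_h(\Z).
\end{equation}
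Lebesgue measure $dq$ in period coordinates is a constant multiple of $m\times m$. The group $\SL_2(\R)$ acts on $\cQ$, linearly in period coordinates. It commutes with $\G$ and preserves both area and $dq$. The Teichm\"uller flow is $\sa_t(x,y)=(e^tx,e^{-t}y)$. The horocycle flow is given in period coordinates by $\sn_s(x,y)=(x+sy,y)$, and $\sa_t\sn_s=\sn_{e^{2t}s}\sa_t$.

We work in a single chart. Fix $(x_0,y_0)$ in the open stratum, with no horizontal or vertical saddle connection and with $x_0,y_0$ uniquely ergodic. Triangulate this flat surface by saddle connections. The absolute values of the real parts of the edges are positive weights on a maximal train track dual to the triangulation, and they represent $x_0$. The imaginary parts represent $y_0$ in the same way. The triangulation persists under small perturbations and under separate scalings of the real and imaginary parts. Thus the period chart is a product of two train track charts (see also \cite{ER26}). This gives open round cones
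$$x_0\in\cV\subset\R^h,\qquad y_0\in\cU\subset\R^h,$$
each identified with an open subset of $\ML\setminus\{0\}$, such that $\cV\times\cU\subset\cQ$ is a period chart. After narrowing the cones, we have for $x,x'\in\cV$ and $y\in\cU$
\begin{equation}\label{e:chart}
i(x,y)=\omega(x,y)\asymp|x||y|,\quad \ell(x)\asymp|x|,\quad\ell(y)\asymp|y|,\quad d(x,x')\asymp|x-x'|,
\end{equation}
and the pairs with $|x|\asymp|y|\asymp1$ lie in a compact subset of $\cQ$. We also fix a vector $z_0\in\cV\cap\Z^h$.

\subsection{Norms}
If $(x,y)$ lies in a fixed compact subset of $\cQ$, then
$$\ell(\g^{-1}z)\asymp i(\g x,z)+i(\g y,z)\ll\ell(z)(\ell(\g x)+\ell(\g y)).$$
So $\|\g^{-1}\|\ll\ell(\g x)+\ell(\g y)\ll\|\g\|$. Applying this to $\g^{-1}$ as well, we get
\begin{equation}\label{e:norm}
\|\g\|\asymp\|\g^{-1}\|\asymp\ell(\g x)+\ell(\g y).
\end{equation}
The following bound is well known (cf.\ \cite{ABEM12}). We include a proof that covers all our surfaces.

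\begin{lem}\label{l:count}
For $T\ge1$ we have $\#\G_T\ll T^h$.
\end{lem}
\begin{proof}
Take three independent pseudo-Anosov classes with attracting laminations in $\cV$. By north--south dynamics \cite{Iva92}, they have powers $f_1,f_2,f_3$ such that every nonzero lamination is mapped into $\cV$ by at least two of these powers. Choose $f_1',f_2',f_3'$ in the same way for $\cU$.

Let $\g\in\G_T$ and consider the nine products $\sigma=f_j\g (f_k')^{-1}$. At most three have $\sigma z_0\notin\cV$, and at most three have $\sigma^{-1}y_0\notin\cU$. Choose one of the others. It maps $(z_0,\sigma^{-1}y_0)$ to $(\sigma z_0,y_0)$, and both points lie in $\cV\times\cU$. By \eqref{e:local}, $z=\sigma z_0$ is an integer vector, and $|z|\ll T$. Moreover $|\sigma^{-1}y_0|\asymp i(z,y_0)\asymp|z|$, so $\sigma^{-1}(z,y_0/|z|)$ lies in a fixed compact set. By \eqref{e:proper}, each $z$ arises from $O(1)$ elements $\sigma$.
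\end{proof}

\subsection{A linear semigroup}
Consider the semigroup
$$\Lambda=\{\g\in\G:\g\cV\subseteq\cV,\ \g^{-1}\cU\subseteq\cU\},$$
and let $\Lambda_R=\{\g\in\Lambda:R\le\|\g\|<2R\}$.

\begin{lem}\label{l:semi}
The following statements hold.
\begin{enumerate}
\item For $\g\in\Lambda$ there is $B_\g\in\GL_h(\Z)$ such that $\g x=B_\g x$ for all $x\in\cV$ and $\g^{-1}y=B_\g^{-1}y$ for all $y\in\cU$. For such $x$ and $y$,
$$|\g x|\asymp\|\g\||x|,\qquad|\g^{-1}y|\asymp\|\g\||y|.$$
In particular $B_\g^{\pm1}$ has operator norm $O(\|\g\|)$. For $\g,\g'\in\Lambda$ we have $B_{\g\g'}=B_\g B_{\g'}$ and $\|\g\g'\|\asymp\|\g\|\|\g'\|$.
\item The cones $\g\cV$, $\g\in\Lambda_R$, have bounded overlap, uniformly in $R$. So do the cones $\g^{-1}\cU$.
\item There are open cones $x_0\in\cV'\subseteq\cV$ and $y_0\in\cU'\subseteq\cU$ and a number $r_0$ with the following property. If $\g\in\G$, $x\in\cV$ and $y\in\cU$ satisfy $\g x\in\cV'$, $\g^{-1}y\in\cU'$ and $|\g x|\ge r_0|x|$, then $\g\in\Lambda$.
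\end{enumerate}
\end{lem}
\begin{proof}
(1) The element $\g$ maps the connected open subset $\cV\times\g^{-1}\cU$ of our chart into the chart. The locally constant matrix in \eqref{e:local} is therefore constant there, and we call it $B_\g$. Put $r=|\g^{-1}y_0|$. By \eqref{e:chart},
$$|\g x|\asymp i(x,\g^{-1}y_0)\asymp r|x|,\qquad|\g^{-1}y|\asymp i(\g x_0,y)\asymp r|y|.$$
Since $\g z_0$ is a nonzero integer vector, $r\gg1$. Applying \eqref{e:norm} to $(x_0,\g^{-1}y_0/r)$ gives $\|\g\|\asymp r+1/r\asymp r$. The remaining assertions follow because each cone contains a basis.

(2) Suppose that $z\in\g\cV$ with $|z|=R$ and $\g\in\Lambda_R$. By (1), $\g^{-1}(z,y_0/R)$ lies in a fixed compact set. By \eqref{e:proper} there are $O(1)$ such $\g$. The other case is symmetric.

(3) Since $x_0$ is uniquely ergodic, compactness of $\{\ell=1\}$ gives a cone $\cV'$ and $\epsilon_0>0$ such that
$$x\in\cV',\quad z\ne0,\quad i(x,z)\le\epsilon_0\ell(x)\ell(z)\qquad\Longrightarrow\qquad z\in\cV.$$
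Choose $\cU'$ likewise. Let $\g,x,y$ be as in the statement, scaled so that $|x|=|y|=1$, and put $r=|\g x|$. Then $|\g^{-1}y|\asymp i(\g x,y)\asymp r$. For every unit vector $x'\in\cV$,
$$\ell(\g x')\gg i(\g x',y)=i(x',\g^{-1}y)\gg r,\qquad i(\g x,\g x')=i(x,x')\ll1.$$
Hence $\g x'\in\cV$ if $r_0$ is large enough. In the same way $\g^{-1}\cU\subseteq\cU$.
\end{proof}

Fix open balls $D_1\subset D_2\subset D_3\subset D_4$ centered at $x_0$, with strictly increasing radii and with $\overline{D_4}\subset\cV'$. Fix also a ball $U$ centered at $y_0$ with $\overline U\subset\cU'$.

\subsection{Spectral gap}
Let $X$ be the quotient by $\G$ of the unit area locus in $\cQ$, and let $\nu$ be the Masur--Veech probability measure on $X$. For a bounded, compactly supported function $\Phi$ on $\cQ$, put
$$\widetilde\Phi(q)=\sum_{\g\in\G}\Phi(\g q),\qquad\overline\Phi(a)=\int_X\widetilde\Phi(\sqrt a\,x,\sqrt a\,y)\,d\nu(x,y).$$
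By unfolding and homogeneity, there is a constant $c_\Sigma>0$ such that
\begin{equation}\label{e:unfold}
\int_{\area(q)\le a}\Phi(q)\,dq=c_\Sigma\int_0^a\overline\Phi(b)\,b^{h-1}db.
\end{equation}

The representation of $\SL_2(\R)$ on $L^2_0(X,\nu)$ has a spectral gap \cite{AR12,AG13}. In particular $\sa_t$ is mixing. By \cite{CHH88} and a summation over $\SO(2)$-types, there is $0<\kappa<1/2$ such that
\begin{equation}\label{e:decay}
|\langle\Psi\circ\sn_s,\Psi\rangle|\ll(1+|s|)^{-2\kappa}\cS(\Psi)^2\qquad(\Psi\in L^2_0(X,\nu)).
\end{equation}
Here $\cS(\Psi)$ is the sum of the $L^2$ norms of $\Psi$ and of its derivative along $\SO(2)$. As in \cite{Kel16}, this gives an effective mean ergodic theorem. The value of $\kappa$ will not matter.

\begin{lem}\label{l:ergodic}
Let $\cK\subset\cQ$ be compact, and let $\Phi\in C^1_c(\cV\times\cU)$ be supported in $\cK$. For all $L\ge1$ and $t\in\R$,
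$$\int_\cK\Big|\frac1L\int_0^L\widetilde\Phi(\sn_s\sa_tq)\,ds-\overline\Phi(\area(q))\Big|\,dq\ll_\cK L^{-\kappa}\|\Phi\|_{C^1}.$$
\end{lem}
\begin{proof}
Fix an area $a$, and regard the restriction of $\widetilde\Phi-\overline\Phi(a)$ to that level as a function $\Psi\in L^2_0(X,\nu)$. By \eqref{e:proper} and the linearity of the action in the chart, $\cS(\Psi)\ll_\cK\|\Phi\|_{C^1}$. Expanding the square and using \eqref{e:decay} gives
$$\Big\|\frac1L\int_0^L\Psi\circ\sn_s\,ds\Big\|_2\ll L^{-\kappa}\cS(\Psi).$$
Composition with $\sa_t$ preserves this norm, and $\cK$ projects to $\G\backslash\cQ$ with bounded multiplicity. Apply the Cauchy--Schwarz inequality and integrate over $a$.
\end{proof}

\subsection{The Kakeya maximal inequality}
A $\delta$-tube is the $\delta$-neighborhood of a unit line segment.

\begin{thm}\label{t:kakeya}
Let $k\ge2$ and $\epsilon>0$. For every $0<\delta<1$ and every family $\mathbb T$ of $\delta$-tubes in $\R^k$ with $\delta$-separated directions,
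$$\Big\|\sum_{\mathsf T\in\mathbb T}1_{\mathsf T}\Big\|_{L^{k/(k-1)}(\R^k)}\ll_{k,\epsilon}\delta^{-\epsilon}.$$
\end{thm}

This follows from the local smoothing theorem of \cite{OAI26} by the classical chain of implications from local smoothing to Bochner--Riesz \cite{Sog91}, to restriction \cite{Tao99}, and to Kakeya (see \cite{Bou91}).

\section{Proof of main results}
We first use the Teichm\"uller flow to turn the approximation problem into a shrinking target problem for the semigroup $\Lambda$. We then solve that problem at the optimal scale, and finally deduce Theorem \ref{t:main}.

\subsection{Reduction to a shrinking target problem}
Let $\Omega=D_2\times U$. A \emph{return} of $q=(u,y)\in\Omega$ is a pair $(t,\sigma)\in\N\times\G$ with $\sigma\sa_tq\in\Omega$, and we then call $t$ a \emph{return time}. For a return, put $N=e^t$ and $\lambda=N\sigma u\in D_2$. By \eqref{e:norm} we have $\|\sigma\|\asymp N$. Thus, for all $\g\in\G$,
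\begin{equation}\label{e:renorm}
\g\sigma u=\frac{\g\lambda}N,\qquad\|\g\sigma\|\ll N\|\g\|.
\end{equation}
The exponent $1/2$ therefore corresponds to hitting targets of radius about $1/N$ by points $\g\lambda/N$ with $\|\g\|\asymp N$. The elements $\sigma$ play the part of the continued fraction matrices in \cite{LN12a}.

\begin{lem}\label{l:return}
Returns have the following properties.
\begin{enumerate}
\item Almost every $q\in\Omega$ has infinitely many return times $t_1<t_2<\cdots$, and $t_{j+1}/t_j\to1$.
\item If $t$ is a return time of $(u,y)$, then for every $C>0$,
$$\#\{\g\in\G:\|\g\|\le e^{2t},\ \ell(\g u)\le C\}\ll_Ce^{ht}.$$
\item Let $Z_t\subseteq D_2\times D_1$ be measurable sets with $\sum_{t\in\N}\vol(Z_t)<\infty$. For almost every $((u,y),v)\in\Omega\times D_1$, only finitely many returns satisfy $(e^t\sigma u,v)\in Z_t$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The image of $\Omega$ in $\G\backslash\cQ$ lies in a region of bounded area. Such a region is invariant under $\sa_1$ and has finite measure. By the pointwise ergodic theorem, the return times of almost every point of $\Omega$ have a positive density in $\N$.

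(2) Let $(\lambda,y')=\sigma\sa_t(u,y)\in\Omega$. For each $\g$ being counted,
$$\ell(\g\sigma^{-1}\lambda)=e^t\ell(\g u)\ll_Ce^t,\qquad\ell(\g\sigma^{-1}y')=e^{-t}\ell(\g y)\ll e^t.$$
So $\|\g\sigma^{-1}\|\ll_Ce^t$ by \eqref{e:norm}, and Lemma \ref{l:count} applies.

(3) Put $Z_t(v)=\{(\lambda,y')\in\Omega:(\lambda,v)\in Z_t\}$. The set of $q\in\Omega$ with $\sigma\sa_tq\in Z_t(v)$ for some $\sigma$ has measure at most
$$\sum_{\sigma\in\G}\vol(\sigma\sa_t\Omega\cap Z_t(v))\ll\vol(Z_t(v)),$$
by \eqref{e:proper}. Integrate over $v$ and apply the Borel--Cantelli lemma.
\end{proof}

\subsection{Solution of the shrinking target problem}
The aim of this subsection is the following estimate.

\begin{thm}\label{t:shrinking}
For every $0<\epsilon<1$ there is $c>0$ such that the set
$$E_N=\{(\lambda,x)\in D_2\times D_2:\ |\g\lambda-Nx|>N^\epsilon\text{ for all }\g\in\Lambda\}$$
satisfies $\vol(E_N)\ll_\epsilon N^{-c}$ for all $N\ge1$.
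\end{thm}

We begin by defining a smoothed counting function. Fix an even smooth probability density $\rho$ supported in the unit ball of $\R^h$, and write $\rho_K(z)=K^h\rho(Kz)$. Fix a Schwartz function $\phi\ge\rho$ whose Fourier transform is supported in the unit ball. By Lemma \ref{l:semi}(1), there is $C_0$ such that
$$S^{-1}wD_4\subseteq\cV_*:=\{\lambda\in\cV:C_0^{-1}<|\lambda|<C_0\}\qquad\text{for all }S\ge1,\ w\in\Lambda_S.$$
Choose $C_1\ge1$ so that $\omega(x,y_0)/\omega(\lambda,y_0)\in[C_1^{-1},C_1]$ for all $x\in\overline{D_4}$ and $\lambda\in\overline{\cV_*}$. Then fix a nonnegative $\psi\in C_c^\infty(\cU')$ that is positive on the segment $[C_1^{-1},C_1]y_0$. For large $R$ and $\lambda,x\in\R^h$, define
\begin{equation}\label{e:F}
F_R(\lambda,x)=\sum_{\g\in\Lambda}b_R(\g)\,\phi(B_\g\lambda-Rx),\qquad b_R(\g)=\int_\cU\psi(y)\psi(\g^{-1}y/R)\,dy.
\end{equation}
The weights $b_R(\g)$ are bounded and nonnegative, and they vanish unless $\|\g\|\asymp R$. In particular the sum has $O(R^h)$ terms.

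The first estimate says that the orbit points do not cluster. From now on $p=1+1/h$.

\begin{prop}\label{p:kakeya}
For every $\epsilon>0$,
$$\int_{\cV_*}\int_{\R^h}F_R(\lambda,x)^p\,dx\,d\lambda\ll_\epsilon R^\epsilon.$$
\end{prop}
\begin{proof}
Fix $\lambda\in\R^h$ and $j\in\Z^h$. For each $\g$ with $b_R(\g)\ne0$, the set
$$\mathsf T_{\g,j}=\{(s,x)\in[0,1]\times\R^h:\ |B_\g(\lambda+sz_0)-Rx-j|\le\sqrt h\}$$
is covered by $O(1)$ tubes of radius $1/R$ parallel to $(1,B_\g z_0/R)$. The vectors $B_\g z_0/R$ lie in a bounded part of $R^{-1}\Z^h$. Since $B_\g z_0\in\g\cV$, Lemma \ref{l:semi}(2) shows that each of them occurs for only $O(1)$ elements $\g$. The tubes therefore split into $O(1)$ families with $1/R$-separated directions. Theorem \ref{t:kakeya} in $\R^{h+1}$ gives
$$\Big\|\sum_{\g:\,b_R(\g)\ne0}1_{\mathsf T_{\g,j}}\Big\|_p\ll_\epsilon R^{\epsilon/p},$$
uniformly in $\lambda$ and $j$.

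Let $\phi_j$ be the maximum of $\phi$ on $j+[0,1]^h$. Then $\sum_j\phi_j<\infty$, and $F_R(\lambda+sz_0,x)\ll\sum_j\phi_j\sum_\g1_{\mathsf T_{\g,j}}(s,x)$. By the triangle inequality,
$$\int_0^1\int_{\R^h}F_R(\lambda+sz_0,x)^p\,dx\,ds\ll_\epsilon R^\epsilon.$$
Now integrate over $\lambda$ in the bounded set $\cV_*-[0,1]z_0$.
\end{proof}

The second estimate says that, after some averaging in $\lambda$, most targets receive their share of orbit points. It uses the near invariance of a small ball under the horocycle flow, a device familiar from \cite{Ven10}. We write $r_+=\max(r,0)$.

\begin{prop}\label{p:low}
There is $c_0>0$ such that, for all large $R$ and every probability density $f\in C^1_c(\cV_*)$,
$$\int_{D_2}\Big(c_0-\int F_R(\lambda,x)f(\lambda)\,d\lambda\Big)_+dx\ll R^{-\kappa/2}\|f\|_{C^1}.$$
\end{prop}
\begin{proof}
Put $R=e^t$ and $\Phi(\lambda,y)=f(\lambda)\psi(y)$. For $x'\in D_4$ and $y\in\supp\psi$,
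$$\widetilde\Phi(\sa_t(x',y))=\sum_{\g\in\G}f(R\g^{-1}x')\psi(\g^{-1}y/R)=\sum_{\g\in\Lambda}f(RB_\g^{-1}x')\psi(\g^{-1}y/R).$$
Indeed, Lemma \ref{l:semi}(3), applied to $R\g^{-1}x'$ and $y$, shows that every nonzero term of the first sum has $\g\in\Lambda$. For $\g\in\Lambda$, the points $\g^{-1}x'$ and $B_\g^{-1}x'$ coincide as soon as one of them lies in $\cV$.

Let $x\in D_2$. Using $\phi\ge\rho$ and substituting $x'=B_\g\lambda/R$ in each term of \eqref{e:F}, we obtain
$$\int F_R(\lambda,x)f(\lambda)\,d\lambda\ge I(x):=\iint\rho_R(x'-x)\psi(y)\,\widetilde\Phi(\sa_t(x',y))\,dx'dy.$$
Let $0\le s\le R^{-3/2}$, and substitute $x'+sy$ for $x'$. This changes $\rho_R(\cdot-x)$ by $O(R^{-1/2})$ in $L^1$, while $\widetilde\Phi\ll\|f\|_\infty$ by \eqref{e:proper}. Also $\sa_t(x'+sy,y)=\sn_{R^2s}\sa_t(x',y)$. Averaging over $s$ gives, with $L=R^{1/2}$,
$$I(x)=\iint\rho_R(x'-x)\psi(y)\,\frac1L\int_0^L\widetilde\Phi(\sn_s\sa_t(x',y))\,ds\,dx'dy+O(R^{-1/2}\|f\|_\infty).$$
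Let $I_0(x)$ be the last integral with the horocycle average replaced by $\overline\Phi(\omega(x',y))$. Since $\int\rho_R(x'-x)\,dx=1$, Lemma \ref{l:ergodic} gives
$$\int_{D_2}|I(x)-I_0(x)|\,dx\ll R^{-\kappa/2}\|f\|_{C^1}.$$

It remains to bound $I_0$ from below. Differentiating \eqref{e:unfold}, we find
$$\overline\Phi(a)=\int f(\lambda)J(\lambda,a)\,d\lambda,\qquad J(\lambda,a)=\frac{a^{1-h}}{c_\Sigma}\,\frac d{da}\int_{\omega(\lambda,y)\le a}\psi(y)\,dy.$$
The function $J$ is continuous and nonnegative on $\overline{\cV_*}\times(0,\infty)$. It is positive whenever the hyperplane $\omega(\lambda,\cdot)=a$ meets $\{\psi>0\}$. By the choice of $\psi$, we have $\psi(y_0)J(\lambda,\omega(x',y_0))>0$ for all $\lambda\in\overline{\cV_*}$ and $x'\in\overline{D_4}$. Hence
$$c_0=\min_{\lambda\in\overline{\cV_*},\ x'\in\overline{D_4}}\int\psi(y)J(\lambda,\omega(x',y))\,dy$$
is positive. Since $f$ and $\rho_R$ are probability densities, $I_0(x)\ge c_0$.
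\end{proof}

These two propositions do not yet bound $\vol(E_N)$, because $F_R$ might oscillate rapidly in $\lambda$ and be negligible on most of its domain. We remove this oscillation by averaging over a second, much shorter, family of mapping classes $w$. The family must have nearly the largest possible size, and the cones $w^{-1}\cU$ must be narrow. Put $\theta=1/(10h)$.

\begin{lem}\label{l:family}
There is $A>0$ with the following property. For every sufficiently small $\eta>0$ there are $1\le S\le\eta^{-A}$ and $\cW\subseteq\Lambda_S$ such that $\#\cW\ge\eta^\theta S^h$ and, for each $w\in\cW$, any two unit vectors in $w^{-1}\cU$ are at distance at most $\eta$.
\end{lem}
\begin{proof}
Fix a compact set $Y\subset U$ of positive measure consisting of uniquely ergodic laminations. Put $\Omega'=D_1\times Y$ and $S_0=e^t$. By mixing on each area level,
$$\sum_{\g\in\G}\vol\{q\in\Omega':\g^{-1}\sa_tq\in\Omega'\}$$
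tends to a positive limit as $t\to\infty$. Each term is $\ll m(S_0^{-1}\g D_1)\ll S_0^{-h}$. So, for large $S_0$, the set $\cA$ of those $\g$ giving a nonzero term has $\gg S_0^h$ elements. By Lemma \ref{l:semi}, each $\g\in\cA$ lies in $\Lambda$ and has $\|\g\|\asymp S_0$.

For $\g\in\cA$ the cone $\g^{-1}\cU$ meets $Y$, and any $y,y'$ in this cone satisfy
$$i(y,y')=i(\g y,\g y')\ll S_0^{-2}|y||y'|.$$
By compactness of $Y$ and unique ergodicity, the aperture of $\g^{-1}\cU$ tends to zero as $S_0\to\infty$, uniformly in $\g\in\cA$. Since $Y$ is a compact subset of $\cU$, so does its diameter in the Hilbert projective metric of $\cU$. Given $0<\Delta<1$, take $S_0$ so large that all these diameters are at most $\Delta$. By Birkhoff's theorem \cite{Bir57}, each $B_\g^{-1}$ with $\g\in\cA$ then contracts the Hilbert metric by a factor at most $\tanh(\Delta/4)\le\Delta$. If $w=\g_1\cdots\g_k$ with all $\g_j\in\cA$, it follows that the unit vectors in $w^{-1}\cU$ form a set of diameter $O(\Delta^k)$.

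We now count these products. Let $C\ge8$ be a sufficiently large constant, independent of $\Delta$, $S_0$ and $k$. We have $\#\cA\ge S_0^h/C$. Since $wx_0\in\g_1\cV$, Lemma \ref{l:semi}(2) shows that $w$ determines $\g_1$ up to $C$ choices. By induction, $w$ has at most $C^k$ factorizations. By Lemma \ref{l:semi}(1), $\|w\|$ lies in $[(S_0/C)^k,(CS_0)^k]$, and this interval is covered by at most $C^k$ dyadic intervals. So for some $S$ in this interval, the set $\cW$ of products lying in $\Lambda_S$ satisfies
$$\#\cW\ge C^{-3k}S_0^{hk}\ge C^{-(h+3)k}S^h.$$
Fix $\Delta$ with $\Delta^{\theta/3}\le C^{-(h+3)}$, and then fix a suitable $S_0\ge C$. For small $\eta$, choose $k$ with $\eta^3\le\Delta^k\le\eta^2$. The lemma follows with $A=3\log(CS_0)/\log(1/\Delta)$.
\end{proof}

In the next proof, different $w$ produce oscillations in nearly disjoint sets of frequencies. This use of transversality is in the spirit of \cite{AGT06}. The idea of playing an $L^2$ gain against a Kakeya estimate goes back to Bourgain \cite{Bou91}.

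\begin{proof}[Proof of Theorem \ref{t:shrinking}]
We may assume that $N$ is large, and we allow implied constants to depend on $\epsilon$. Let $\eta=N^{-\vartheta}$, take $S$ and $\cW$ from Lemma \ref{l:family}, and put
$$M=\#\cW,\qquad R=N/S,\qquad K=\eta^{-3}.$$
Since $S\le\eta^{-A}$, we can fix $\vartheta=\vartheta(\epsilon)>0$ so small that
\begin{equation}\label{e:param}
S\le N^{\epsilon/2},\qquad R^{-\kappa/2}S^{h+2}K^{h+1}\le\eta.
\end{equation}
Fix $\chi\in C_c^\infty(D_4)$ with $0\le\chi\le1$ and $\chi=1$ on $D_3$. For $w\in\cW$ let
$$H_w(\lambda,x)=F_R(B_w\lambda/S,x)=\sum_{\g\in\Lambda}b_R(\g)\,\phi\Big(\frac{B_{\g w}\lambda-Nx}S\Big),\qquad G_w=\chi(\lambda)H_w.$$
Norms and inner products below are taken on $\R^h\times D_2$. Convolutions and Fourier transforms act on the variable $\lambda$ only. Write $E=E_N$.

\emph{Step 1: size of $G_w$.} We have $|\det B_w|=1$, and the sets $S^{-1}wD_4\subseteq\cV_*$ have bounded overlap. A change of variables and Proposition \ref{p:kakeya}, with exponent $\vartheta\theta$, give
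\begin{equation}\label{e:size}
\frac1M\sum_{w\in\cW}\|G_w\|_p^p\ll\frac{S^h}M\int_{\cV_*}\int_{D_2}F_R(\lambda,x)^p\,dx\,d\lambda\ll\eta^{-2\theta}.
\end{equation}

\emph{Step 2: low frequencies.} On $E$, every argument of $\phi$ in the sum defining $H_w$ has length at least $N^\epsilon/S\ge N^{\epsilon/2}$. The rapid decay of $\phi$ gives $\langle G_w,1_E\rangle\ll\eta$. On the other hand, for $\lambda\in D_2$,
$$(\rho_K*G_w)(\lambda,x)=\int F_R(\lambda',x)f(\lambda')\,d\lambda',\qquad f(\lambda')=S^h\rho_K(SB_w^{-1}\lambda'-\lambda).$$
Here $f$ is a probability density supported in $S^{-1}wD_3\subseteq\cV_*$. Since $B_w^{-1}$ has norm $O(S)$, we have $\|f\|_{C^1}\ll S^{h+2}K^{h+1}$. Apply Proposition \ref{p:low} for each $\lambda$ and integrate. By \eqref{e:param},
$$\langle\rho_K*G_w,1_E\rangle\ge c_0\vol(E)-O(\eta).$$
Put $P=\rho_K*1_E-1_E$. This function is bounded by $1$ and supported in $D_3\times D_2$. We have shown that for every $w\in\cW$,
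\begin{equation}\label{e:low}
\vol(E)\ll\eta+|\langle G_w,P\rangle|.
\end{equation}

\emph{Step 3: the frequencies of $G_w$.} Choose a unit vector $y_w\in w^{-1}\cU$. The term indexed by $\g$ in $H_w$ has Fourier transform supported on the vectors $\zeta=B_{\g w}^{\,\top}\xi/S$ with $|\xi|\le1$. The vector
$$y=B_{\g w}^{-1}y_0=w^{-1}\g^{-1}y_0$$
lies in $w^{-1}\cU$ and has $|y|\gg1$, while $\zeta\cdot y=\xi\cdot y_0/S=O(1)$. As $y/|y|$ is within $\eta$ of $y_w$, every frequency $\zeta$ of $H_w$ satisfies
\begin{equation}\label{e:freq}
|\zeta\cdot y_w|\le\eta|\zeta|+O(1).
\end{equation}

Write $\chi=\chi_1+\chi_2$, where $\widehat\chi_1$ is the restriction of $\widehat\chi$ to the ball $|\zeta|\le1/\eta$. Then $\|\chi_2\|_2\ll_j\eta^j$ for every $j$. Since $H_w\ll R^h$, we get $\|\chi_2H_w\|_2\ll\eta$. Let $\zeta_1,\dots,\zeta_h$ be the coordinates in an orthonormal basis whose first vector is $y_w$. By \eqref{e:freq}, the Fourier transform of $\chi_1H_w$ is supported in
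$$\Xi_w=\Big\{\zeta:\ |\zeta_1|\le2\eta\sum_{j\ge2}|\zeta_j|+\frac{C_2}\eta\Big\}$$
for a suitable constant $C_2$. Let $\Pi_w$ be the Fourier multiplier with symbol $1_{\Xi_w}$. Then $\|G_w-\Pi_wG_w\|_2\ll\eta$, and so
\begin{equation}\label{e:project}
\langle G_w,P\rangle=\langle G_w,\Pi_wP\rangle+O(\eta).
\end{equation}

The complement of $\Xi_w$ is the disjoint union of two sets, each an intersection of $2^{h-1}$ half-spaces. By the theorem of M.~Riesz, the indicator of a half-space is a multiplier on $L^{2h}$, with norm independent of the half-space. Hence
\begin{equation}\label{e:riesz}
\|\Pi_wP\|_{2h}\ll\|P\|_{2h}\ll1.
\end{equation}

\emph{Step 4: orthogonality.} Fix $\zeta$ with $|\zeta|\ge\eta^{-2}$. If $\zeta\in\Xi_w$, then $|\zeta\cdot y|\ll\eta|\zeta||y|$ for all $y\in w^{-1}\cU$. So $S^{-1}w^{-1}U$ lies in a fixed ball and within $O(\eta)$ of the hyperplane $\zeta^\perp$. This region has volume $O(\eta)$. The sets $S^{-1}w^{-1}U$ have volume $\asymp S^{-h}$, and they have bounded overlap by Lemma \ref{l:semi}(2). Therefore
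$$\#\{w\in\cW:\zeta\in\Xi_w\}\ll\eta S^h\le\eta^{1-\theta}M.$$
For $|\zeta|<\eta^{-2}$ we have instead $|\widehat P|=|\widehat\rho(\zeta/K)-1|\,|\widehat{1_E}|\ll\eta|\widehat{1_E}|$. By Plancherel's theorem,
$$\frac1M\sum_{w\in\cW}\|\Pi_wP\|_2^2\ll\eta^{1-\theta}.$$
Together with \eqref{e:riesz} and the Cauchy--Schwarz inequality, this gives
\begin{equation}\label{e:orth}
\frac1M\sum_{w\in\cW}\|\Pi_wP\|_{h+1}^{h+1}\le\frac1M\sum_{w\in\cW}\|\Pi_wP\|_2\|\Pi_wP\|_{2h}^h\ll\eta^{(1-\theta)/2}.
\end{equation}

Finally, average \eqref{e:low} over $w$, insert \eqref{e:project}, and apply H\"older's inequality with the conjugate exponents $p$ and $h+1$. By \eqref{e:size} and \eqref{e:orth},
$$\vol(E)\ll\eta+\big(\eta^{-2\theta}\big)^{\frac h{h+1}}\big(\eta^{(1-\theta)/2}\big)^{\frac1{h+1}}\ll\eta^{\frac1{4(h+1)}},$$
because $(1-\theta)/2-2\theta h\ge1/4$. This proves the theorem with $c=\vartheta/(4h+4)$.
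\end{proof}

\subsection{Conclusion}
We can now combine Theorem \ref{t:shrinking} with Lemma \ref{l:return}.

\begin{proof}[Proof of Theorem \ref{t:main}]
For $\sigma,\sigma'\in\G$ there is a constant $C$ such that
$$\cN(\sigma u,\sigma'v;T,\delta)\le\cN(u,v;CT,C\delta)$$
for all $T$ and $\delta$. So the properties asserted in (1) and (2) are $\G\times\G$-invariant, and the property in (3) is $\G$-invariant. By ergodicity, the translates of $D_1$ cover almost all of $\ML$. It is therefore enough to consider $u\in D_1$ and, in (1) and (2), $v\in D_1$.

We start with the upper bounds. By Lemma \ref{l:return}(1), for almost every $(u,y)\in\Omega$ the first return time with $e^{2t}\ge T$ satisfies $e^t=T^{1/2+o(1)}$. By Lemma \ref{l:return}(2), for almost every $u\in D_1$ and all $C,\epsilon>0$,
\begin{equation}\label{e:total}
\#\{\g\in\G_T:\ell(\g u)\le C\}\ll_{u,C,\epsilon}T^{h/2+\epsilon}.
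\end{equation}
Fix such a $u$. For $\alpha>0$, \eqref{e:chart} and \eqref{e:total} give
$$\int_{D_1}\cN(u,v;2T,T^{-\alpha})\,dv\ll_{u,\epsilon}T^{h(1/2-\alpha)+\epsilon}.$$
Apply Markov's inequality and the Borel--Cantelli lemma along $T=2^j$, for all rational $\alpha,\epsilon>0$, and use the monotonicity of $\cN$. We find that for almost every $v\in D_1$ and all $\alpha,\epsilon>0$,
\begin{equation}\label{e:upper}
\cN(u,v;T,T^{-\alpha})\le T^{h(1/2-\alpha)+\epsilon}\qquad\text{for all large }T.
\end{equation}
This is the upper bound in (2). For $\alpha>1/2$ it shows that the count vanishes for large $T$. Hence $\hat\mu(u,v)\le1/2$, and taking $T=\|\g\|$ shows that $\mu(u,v)\le1/2$.

For the lower bounds, fix rational numbers $0<\beta<1/2$ and $0<\epsilon<1-2\beta$. For $t\in\N$ put $N=e^t$ and $\delta=N^{-2\beta}$. Let $Z_t$ be the set of $(\lambda,v)\in D_2\times D_1$ for which $\{x:(\lambda,x)\in E_N\}$ covers at least half of the Euclidean ball of radius $\delta$ about $v$. By Fubini's theorem $\vol(Z_t)\le2\vol(E_N)$, and this is summable over $t$ by Theorem \ref{t:shrinking}. By Lemma \ref{l:return}(3), for almost every $((u,y),v)$, all returns with $t$ large satisfy $(\lambda,v)\notin Z_t$, where $\lambda=N\sigma u$.

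For such a return, half of the ball of radius $\delta$ about $v$ is covered by balls of radius $N^{\epsilon-1}\le\delta$ centered at points $\g\lambda/N$ with $\g\in\Lambda$. So there are $\gg(\delta N^{1-\epsilon})^h$ elements $\g\in\Lambda$ with $|\g\lambda/N-v|\le2\delta$. Each has $\|\g\|\asymp N$ by Lemma \ref{l:semi}(1). By \eqref{e:renorm}, there is a constant $C$ such that
$$\cN(u,v;CN^2,CN^{-2\beta})\gg N^{h(1-2\beta-\epsilon)}.$$
Given a large $T$, use the last return time with $CN^2\le T$. Then $N=T^{1/2+o(1)}$ by Lemma \ref{l:return}(1). For every $\alpha<\beta$ we obtain
$$\cN(u,v;T,T^{-\alpha})\ge T^{h(1/2-\beta-\epsilon/2)+o(1)}.$$
Letting $\beta\downarrow\alpha$ and $\epsilon\downarrow0$ completes the proof of (2). For $\alpha<1/2$ the count tends to infinity, and each $\g$ that it counts satisfies $d(\g u,v)\le\|\g\|^{-\alpha}$. Thus both exponents are at least $1/2$, which proves (1).

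For (3), fix $u$ satisfying \eqref{e:total} and with $\mu(u,v)=1/2$ for almost every $v$. Let $\alpha\ge1/2$ and $0<\alpha'<\alpha$. If $\mu(u,v)\ge\alpha$ and $\ell(v)<C$, then $v$ lies in infinitely many of the balls with center $\g u$ and radius $\|\g\|^{-\alpha'}$, where $\ell(\g u)\le C$. By \eqref{e:total}, the $s$-th powers of these radii are summable when $\alpha's>h/2$. So the dimension is at most $h/(2\alpha)$.

Conversely, let $0<\beta<1/2$. Almost every point of $D_1$ lies in infinitely many of the Euclidean balls with center $\g u\in D_2$ and radius $\|\g\|^{-\beta}$. We use the mass transference principle \cite{BV06}: if $0<s<h$, $r_j\to0$, and the limsup of a sequence of balls of radii $r_j^{s/h}$ has full measure in $D_1$, then the limsup of the concentric balls of radii $r_j$ has Hausdorff dimension at least $s$. Taking the radii $\|\g\|^{-\alpha}$ and $s=h\beta/\alpha$, we see that $\{v:\mu(u,v)\ge\alpha\}$ has dimension at least $h\beta/\alpha$. Letting $\beta\uparrow1/2$ gives the value $h/(2\alpha)=(3g-3+n)/\alpha$.
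\end{proof}

\end{document}
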